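\documentclass[11pt]{amsart}
\usepackage{latexsym,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\Lop}{\mathcal L}
\newcommand{\Om}{\mathcal O}
\newcommand{\ba}{{\bf a}}
\newcommand{\one}{{\bf 1}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Asymptotic stability of melting in the two-phase Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the melting of an ice ball in the classical two-phase Stefan problem is stable under arbitrary non-radial perturbations, in every dimension $n\ge2$. More generally, ice that vanishes at a point without flattening does so stably, as an ellipsoid and at a universal rate. The proof combines orthogonality conditions and a weighted energy estimate with a bound on the amount of water that refreezes.
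\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the last moments of a piece of ice melting in water, and the stability of what is seen there. The model is the classical two-phase Stefan problem. The temperature $\theta(x,t)$, $x\in\R^n$, $n\ge2$, is positive in the water and negative in the ice, and it satisfies
\begin{gather*}
\theta_t=\Delta\theta\quad\text{in }\{\theta>0\},\qquad b\,\theta_t=\Delta\theta\quad\text{in }\{\theta<0\},\\
\mathcal V=|\nabla\theta_+|-|\nabla\theta_-|\quad\text{on the interface}.
\end{gather*}
Here $\theta_\pm=\max(\pm\theta,0)$, $b>0$, and $\mathcal V$ is the speed at which the interface moves into the ice. Arbitrary conductivities, heat capacities and latent heat reduce to this form by a change of units in each phase. We use the weak formulation
\begin{equation}\label{eq:stefan}
H_t=\Delta\theta,\qquad H=\theta_+-b\,\theta_--\chi ,
\end{equation}
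where $H$ is the enthalpy and $\chi\in[0,1]$ is the solid fraction, with $\chi=0$ on $\{\theta>0\}$ and $\chi=1$ on $\{\theta<0\}$. A \emph{solution} is a bounded distributional solution of~\eqref{eq:stefan} with $\theta$ continuous and $\nabla\theta\in L^2_{loc}$. Then $H$ and $\chi$ are weakly continuous in time.

Two basic facts are known for the Cauchy problem with bounded data. The flow contracts $L^1$-distances between enthalpies (\cite{BC}, \cite{Vi}), and for $t>0$ the temperature has a local modulus of continuity that depends only on $n$, $b$ and $\|H(0)\|_\infty$ (\cite{CE}, \cite{Di}).

We write $I(t):=\{x:\theta(x,t)\le0\}$ for the ice at time $t$.
\begin{definition}
A point $(\ba,T)$ is a \emph{melting point} if, in some neighborhood of it, $I(T)=\{\ba\}$ and $I(t)=\emptyset$ for $t>T$. It is \emph{non-flat} if there are $K_0>1$ and $R(t)>0$ such that, in that neighborhood,
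\[
B_{R(t)}(\ba)\subset\{\theta(\cdot,t)<0\}\subset I(t)\subset B_{K_0R(t)}(\ba)\qquad\text{for }t<T .
\]
\end{definition}
A \emph{unit ellipsoid} is an open ellipsoid centered at $0$ with the same capacity as the unit ball. In terms of its semi-axes $d_i$ this means
\[
d_1+d_2=2\quad(n=2),\qquad \int_0^\infty\prod_{i=1}^n(d_i^2+s)^{-1/2}\,ds=\frac2{n-2}\quad(n\ge3).
\]
With $\gamma$ denoting Euler's constant, define
\[
\lambda_n(s):=\begin{cases}2e^{-\frac{1+\gamma}2}\,\sqrt s\;e^{-\sqrt{|\log s|/2}},&n=2,\\[1mm]
\sqrt s\,\big(c_n/|\log s|\big)^{\frac1{n-2}},&n\ge3,\end{cases}
\qquad c_n:=\frac{2(4\pi)^{n/2}}{(n-2)^2|\mathbb S^{n-1}|}.
\]
For instance $\lambda_3(s)=4\sqrt{\pi s}/|\log s|$. We prove:

\begin{theorem}\label{th:main}
Let $(\ba,T)$ be a non-flat melting point of a solution $\theta$.
\begin{enumerate}
\item There is a unit ellipsoid $E$ such that for every $\eta\in(0,1)$ and all $t<T$ sufficiently close to $T$ we have, in a fixed neighborhood of $\ba$,
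\[
\ba+(1-\eta)\lambda_n(T-t)E\subset\{\theta(\cdot,t)<0\}\subset I(t)\subset\ba+(1+\eta)\lambda_n(T-t)E .
\]
\item Let $\theta_j$ be solutions converging to $\theta$ uniformly near $(\ba,T)$. Then for large $j$ the last ice of $\theta_j$ in a fixed neighborhood of $(\ba,T)$ disappears at a single non-flat melting point $(\ba_j,T_j)$. In particular $(1)$ holds there with a unit ellipsoid $E_j$. Moreover $(\ba_j,T_j,E_j)\to(\ba,T,E)$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{co:radial}
Let $H$ be a radial solution of the Cauchy problem in which a ball of ice, with $\theta<0$ inside and $\theta>0$ outside, disappears at the melting point $(0,T)$. For every $M$ there is $\delta>0$ with the following property. Each solution $\tilde H$ with
\[
\|\tilde H(0)\|_{L^\infty}\le M,\qquad\|\tilde H(0)-H(0)\|_{L^1}\le\delta
\]
loses its last ice near $(0,T)$ at a single point, according to the law of Theorem~\ref{th:main}$(1)$. As $\delta\to0$, this point tends to $(0,T)$ and its ellipsoid tends to the unit ball.
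\end{cor}

{\bf Remark.} The perturbation need not be symmetric or regular. The initial interface may be rough, the ice may contain water or mushy inclusions, and the front may move in both directions.

{\bf Remark.} We do not treat ice whose eccentricity is unbounded as $t\to T$, and we do not determine which ellipsoids occur. The theorem locates the interface but makes no claim about its smoothness.

\subsection{Notation}
Balls centered at the origin are denoted by $B_\varrho$, and $Q_\varrho:=B_\varrho\times(-\varrho^2,0]$. We fix $\zeta\in C_c^\infty(B_{1/2})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{1/4}$. For $t<0$ we set $G(x,t):=(4\pi|t|)^{-n/2}e^{-|x|^2/4|t|}$, so that $G_t=-\Delta G$. The Newtonian kernel is $\Phi$, with $-\Delta\Phi=\delta_0$. For a symmetric matrix $A$ we put $p_A(x):=\frac12x\cdot Ax$. The function
\[
g:=\theta-H=\chi+(b-1)\theta_-
\]
is supported in the ice, and $g=(1+O(\|\theta_-\|_\infty))\chi$. We write $f_1\sim f_2$ if $f_1/f_2\to1$.

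\subsection{Previous work}
Most of what is known about melting concerns the \emph{one-phase} problem, in which the ice is kept at temperature zero. Radial melting rates were found by \textsc{Herrero \& Vel\'azquez}~\cite{HV}. Ellipsoidal shapes were predicted formally in~\cite{AHV} and~\cite{MKR}. \textsc{Had\v zi\'c \& Rapha\"el}~\cite{HR} proved radial stability in the plane and named non-radial stability as the first open problem. For the radial case in $\R^3$ see~\cite{Zh}.

In the one-phase problem with nonnegative temperature the ice can only recede, and the time integral of $\theta$ solves an obstacle problem (\cite{Du}, \cite{Ca}). On this structure rest the theory of the singular set of \textsc{Figalli, Ros-Oton \& Serra}~\cite{FRS} and the non-radial bounds on extinction rates in~\cite{FRT}. Exact temperature asymptotics and ellipsoidal inclusions for the parabolic obstacle problem are obtained in~\cite[Section 8.1]{Ob}. We claim nothing new for the one-phase problem.

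The two-phase problem has no such structure. Its interfaces are known to be smooth under Lipschitz or flatness assumptions (\cite{ACS1}, \cite{ACS2}). The work closest to ours is the recent preprint of \textsc{Kriventsov \& Weiss}~\cite{KW}, which classifies the melting singularities of \emph{radial} one-phase and two-phase solutions. To our knowledge, Theorem~\ref{th:main} gives the first description of two-phase melting without symmetry, and the first proof that it is stable under non-radial perturbations.

\subsection{Motivation, methods and plan of the paper}
Start at a time when a ball around the melting point is solid, and let $U$ be the time integral of $\theta_+$. We shall see that
\[
\Delta U-U_t=1-\chi+\nu,
\]
where $\nu$ is a nonnegative \emph{measure} that records the heat drawn into the cold ice. It acts as additional latent heat, and it allows water to refreeze. It is small near the melting point provided that this point stays deep inside the ice until the ice has warmed up. That in turn depends on the shape of the ice, which is affected by $\nu$. Moreover, nothing restores the shape: all ellipsoids are neutral, so small errors could add up over infinitely many scales.

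To break this circle we track the neutral parameters. Our test functions and energy estimate are in the spirit of the method of \textsc{Had\v zi\'c}~\cite{Ha} for steady spheres in the Stefan problem with surface tension (see also~\cite{AF}). There the neutral directions are removed by orthogonality conditions, the modulation equations are found by testing the equation against momenta, and an energy estimate controls the rest. Here the neutral parameters are the shape of the ice and the temperature of the surrounding water, and the test functions are Gaussian momenta, as in~\cite{FK} and~\cite{HR}. The loss of temperature turns out to bound the total drift of the shape. This closes a continuity argument for the eccentricity of the ice.

Section~\ref{se:two} introduces $U$ and $\nu$ and normalizes the problem. Section~\ref{se:apriori} contains the a-priori estimates. In Section~\ref{se:orth} we impose the orthogonality conditions and identify the shape. The energy estimate and the melting rate are in Section~\ref{se:energy}, and stability is proved in Section~\ref{se:stab}.

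\section{Melting and freezing. The normalized problem}\label{se:two}
\subsection{Two potentials}
Fix a base time $s$. For $t\ge s$ define
\begin{gather*}
U(t):=\int_s^t\theta_+,\qquad m(t):=\Delta U(t)-\theta_+(t)+\theta_+(s),\\
v(t):=\int_s^t\theta_-,\qquad \nu(t):=\Delta v(t)-b\theta_-(t)+b\theta_-(s).
\end{gather*}
The functions $\theta_\pm$ are continuous and solve their respective heat equations where they are positive, so they are subsolutions. Hence $m(t)$ and $\nu(t)$ are nonnegative measures, nondecreasing and weakly continuous in $t$. Integrating~\eqref{eq:stefan} in time gives
\begin{equation}\label{eq:balance}
\chi(t)=\chi(s)-m(t)+\nu(t).
\end{equation}

\begin{lemma}\label{lm:nondeg}
Assume that $\chi(s)=1$ in an open set $\Om$, and let $t>s$. Then in $\Om$:
\begin{enumerate}
\item On $\{U(t)>0\}$ we have $\chi(t)\le\nu(t)$. If $x$ is in the closure of this set and $\bar B_\varrho(x)\subset\Om$, then $\max_{\bar B_\varrho(x)}U(t)\ge\varrho^2/2n$.
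\item In the interior of $\{U(t)=0\}$ we have $\chi=1$ and $\nu=0$ throughout $[s,t]$. If $\theta(s)<0$ there, then $\theta(t)<0$ there.
\end{enumerate}
If instead $\chi(s)=0$ in $\Om$, then the growth bound in $(1)$ holds for $v$, and $\chi=0$ throughout $[s,t]$ in the interior of $\{v(t)=0\}$.
\end{lemma}
\begin{proof}
If $U(x,t)>0$, then $\theta(s')>0$ near $x$ at some time $s'\le t$. There $\chi(s')=0$, so $m(t)\ge m(s')\ge1$ by~\eqref{eq:balance}. Thus $\chi(t)\le\nu(t)$ and $\Delta U(t)\ge1$ on $\{U(t)>0\}$. The growth bound follows as in~\cite{Ca}, by applying the maximum principle to $U-|\cdot-x|^2/2n$.

In the interior of $\{U(t)=0\}$ we have $m=0$, so $\chi=1+\nu$. This forces $\nu=0$ and $\chi=1$. Then $b\theta_t=\Delta\theta$ and $\theta\le0$, and the strong maximum principle applies. The last statement follows by exchanging the phases.
\end{proof}

\begin{lemma}[Little regrowth]\label{lm:regrow}
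There are $\kappa_0,c,C>0$, depending only on $n$ and $b$, with the following property. Let $\theta$ be a solution near $\bar B_1\times[s,s']$ that is positive on $\partial B_1\times[s,s']$. Assume that in $\bar B_1$ we have $I(s)\subset\bar B_R$ with $R\le1/4$, and $\theta_-(s)\le\kappa\le\kappa_0$. Then for $t\in[s,s']$
\[
I(t)\cap\bar B_1\subset\bar B_{2R},\qquad\theta_-(t)\le C\kappa e^{-c(t-s)/R^2}\quad\text{in }B_1.
\]
\end{lemma}
\begin{proof}
Suppose that $\theta>0$ on $\{3R\le|x|\le1\}\times[s,s'')$, as is true for some $s''>s$. Comparing $\theta_-$ with the first Dirichlet eigenfunction of $B_{4R}$ gives the decay estimate on $[s,s'']$. Hence $v\le C\kappa R^2$. Apply Lemma~\ref{lm:nondeg} in $B_1\setminus\bar B_R$ with $\varrho=R/2$. If $\kappa_0$ is small, it gives $v=0$ and $\chi=0$ for $3R/2<|x|<1$. There $\theta$ is caloric, nonnegative and initially positive, so it is positive up to and including time $s''$. By continuity we can take $s''=s'$.
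\end{proof}

We also need a De Giorgi lemma of the kind used in~\cite{Di}. Its proof is in the appendix.
\begin{lemma}\label{lm:dg}
There is $c_0=c_0(n,b)>0$ such that the following holds for $0<\sigma\le1$. If $\theta\ge-\sigma$ in $Q_\varrho$ and $|\{\theta<\sigma\}\cap Q_\varrho|\le c_0\sigma^{(n+2)/2}|Q_\varrho|$, then $\theta\ge\sigma/2$ in $Q_{\varrho/2}$.
\end{lemma}

\subsection{Normalized solutions}
Fix $K\ge2$. The constant $\epsilon=\epsilon(n,b,K)\le\kappa_0$ will be chosen small; in particular $K\sqrt{8n\epsilon}\le1/8$. A solution defined near $\bar B_1\times[t_0,1]$, where $t_0<-1$, is \emph{normalized} if:
\begin{itemize}
\item[(N1)] $\theta(t_0)<0$ on $\bar B_1$, and with base time $t_0$ we have $U(0,0)=0$ and $U>0$ in $B_1\times(0,1]$;
\item[(N2)] $|\theta|<\epsilon$ on $\bar B_1\times[-1,1]$;
\item[(N3)] $\theta>0$ on $\{1/10\le|x|\le1\}\times[-1,1]$.
\end{itemize}
From now on $U$ and $\nu$ have base time $t_0$, and $I(t)$ denotes the ice in $\bar B_1$. By~\eqref{eq:balance}, and by Lemma~\ref{lm:nondeg}(1) with $t\downarrow0$,
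\begin{equation}\label{eq:U}
\Delta U-\theta_+=1-\chi+\nu,\qquad\chi(0)\le\nu(0).
\end{equation}
We introduce the inner radius and the modulus
\[
r(t):=\sup\{\varrho\le1:\ U(t)=0\text{ on }B_\varrho\},\qquad\omega(\varrho):=\sup_{Q_\varrho}|\theta| .
\]
For $-1\le t<t'\le1$ we have $U(t')\le\epsilon(t'-t)$ on $B_{r(t)}$. So Lemma~\ref{lm:nondeg}(1) gives
\begin{equation}\label{eq:r}
0\le r(t)-r(t')\le\sqrt{2n\epsilon(t'-t)} .
\end{equation}
Thus $r$ is continuous, $r(0)=0$, and $r(t)\le\sqrt{|t|}$ for $t<0$. Repeating the argument in $Q_{\sqrt{|t|}}$,
\begin{equation}\label{eq:r2}
r(t)^2\le2n\,\omega(\sqrt{|t|})\,|t|,\qquad-1\le t<0 .
\end{equation}
Neither bound uses (N3). We call a normalized solution \emph{confined up to $t_*$} if
\begin{equation}\label{eq:conf}
I(t)\subset\bar B_{Kr(t)}\qquad\text{for }-1\le t\le t_*,
\end{equation}
and \emph{confined} if this holds for every $t_*<0$.

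\begin{lemma}\label{lm:normalize}
Let $(\ba,T)$ be a non-flat melting point, and put $K=4K_0^2$. After moving $(\ba,T)$ to the origin and rescaling parabolically, $\theta$ is normalized and $I(t)\subset\bar B_{Kr(t)/2}$ for $-1\le t<0$.
\end{lemma}
\begin{proof}
By continuity, $\theta(0,0)=0$ and $R(t)\to0$. So if $t_0<0$ is close to $0$, a rescaled form of Lemma~\ref{lm:regrow} gives $R(t)\le2K_0R(s)$ for $t_0\le s\le t<0$. Hence $\theta<0$ on $B_{R(t)/2K_0}\times[t_0,t]$, and $U(t)$ vanishes on this ball.

Now rescale by a small factor, so that (N1) and (N2) hold. Then $r(t)<1$ by~\eqref{eq:r2}, so $r(t)\ge R(t)/2K_0$ and $I(t)\subset B_{2K_0^2r(t)}$. Together with~\eqref{eq:r2} this gives (N3) for $t<0$. For $t\ge0$, (N3) is part of the definition of a melting point.
\end{proof}

\section{A-priori estimates}\label{se:apriori}
The \emph{data} of a normalized solution are upper bounds for $|t_0|$ and $\sup|\theta|$, and positive lower bounds for $r(-1)$ and for $\theta$ on the set in (N3). Constants $c,C$ may now depend on $n,b,K$ and the data, but not on $t_*$.

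\begin{lemma}\label{lm:apriori}
There is $N_0=N_0(n)\ge1$ such that the following holds with $N:=(n+4)N_0$, if $\epsilon(n,b,K)$ is small enough. Let $\theta$ be confined up to $t_*\in(-1,0)$. Then $r_*:=r(t_*)>0$, and:
\begin{enumerate}
\item For $-1\le s\le t_*$ and $s\le t\le1$,
\[
I(t)\subset\bar B_{2Kr(s)},\qquad\theta_-(t)\le Cr(s)^Ne^{-c(t-s)/r(s)^2}.
\]
\item For $r_*\le\varrho\le1/2$,
\[
\nu(0)(B_\varrho)\le C\varrho^{n+N},\qquad \sup_{B_\varrho}U(\cdot,0)\le C\varrho^2 .
\]
If moreover $2\varrho\le r(-1)$ and $t_*\le t\le0$, then on $B_{2\varrho}$ the function $U(t)$ differs by at most $C\varrho^{N+2}$ from a function whose Laplacian is bounded by $C$.
\item $\theta(x,t)\ge c|x|^{N_0}$ whenever $-1/2\le t\le t_*$ and $4Kr(t)\le|x|\le1/10$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $r_*=0$. By Lemma~\ref{lm:regrow}, $I(t)\subset\{0\}$ for $t\ge t_*$. Then $\chi=0$ a.e., so $\theta$ is caloric and nonnegative, hence positive for $t>t_*$. This contradicts $U(0,0)=0$.

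We first prove (3), which fixes $N_0$. Let $t\le t_*$ and $4Kr(t)\le\varrho:=|x|\le1/10$. By~\eqref{eq:r} and~\eqref{eq:conf}, $\theta$ is positive and caloric in $\{\varrho/2<|x'|<4\varrho\}\times(t-4\varrho^2,t]$. Harnack's inequality gives
\[
\theta(x,t)\ge2^{-N_0}\theta(2x,t-\varrho^2),\qquad N_0=N_0(n).
\]
Also $4Kr(t-\varrho^2)\le2\varrho$ by~\eqref{eq:r}. So we may iterate until we reach the set in (N3), which uses less than $1/50$ units of time. This proves (3).

For (1), put $\kappa(s):=\sup_{B_1}\theta_-(s)$. Lemma~\ref{lm:regrow} gives the inclusion, and
\[
\kappa(t)\le C\kappa(s)e^{-c(t-s)/(Kr(s))^2}
\]
with $c,C$ depending only on $n,b$. If $r(t)=r(s)/2$, then $t-s\ge r(s)^2/8n\epsilon$ by~\eqref{eq:r}. So $\kappa(t)\le2^{-N}\kappa(s)$ if $\epsilon$ is small. By iteration $\kappa(s)\le Cr(s)^N$ for $s\le t_*$, and (1) follows.

In (2) we may assume $2\varrho\le r(-1)$, since otherwise both bounds follow from the definitions of $U$ and $\nu$. Choose $s\le t_*$ with $r(s)=2\varrho$. In $B_{2\varrho}$ we have $U(s)=0$ and $\nu(s)=0$ by Lemma~\ref{lm:nondeg}(2). Hence for $s\le t\le0$, in that ball,
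\[
U(t)=\tilde u+\tilde v,\qquad\nu(t)=\Delta\tilde v-b\theta_-(t)+b\theta_-(s),
\]
where $\tilde u:=\int_s^t\theta$ and $\tilde v:=\int_s^t\theta_-$. By (1), $0\le\tilde v\le C\varrho^{N+2}$. Testing the formula for $\nu$ with a cut-off function gives the bound on $\nu$. Finally, $\Delta\tilde u=H(t)-H(s)$ is bounded, $\tilde u\ge-C\varrho^{N+2}$, and $\tilde u\le0$ at the origin. Harnack's inequality gives $\tilde u\le C\varrho^2$ on $B_\varrho$.
\end{proof}

\section{Orthogonality conditions. The asymptotic shape}\label{se:orth}
\subsection{Heuristics}
For a bounded function $h$ with compact support put $V_h:=(\Phi*h)(0)-\Phi*h$, and write $V_E$ when $h=\one_E$. We use the following classical fact (see~\cite{DF}). For each positive definite $A$ with $\operatorname{tr}A=1$ there is a unique unit ellipsoid $E_A$ such that, for all $\lambda>0$,
\begin{equation}\label{eq:ell}
V_{\lambda E_A}=p_A\ \text{ on }\lambda\bar E_A,\qquad V_{\lambda E_A}<p_A\ \text{ outside }\lambda\bar E_A .
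\end{equation}
When the temperature is small, the motion resembles the contraction of a bubble in a Hele-Shaw cell (cf.~\cite{EE}). In that flow the sets $\lambda E_A$ shrink homothetically, with $U=p_A-V_{\lambda E_A}$. So $A$ is a neutral parameter. We fix it at each time by writing
\[
\zeta U=p_{\A(t)}+w,\qquad\int w\,\partial_{x^i}\partial_{x^k}G\,dx=0\quad(1\le i,k\le n).
\]
These orthogonality conditions say that $\A(t)=\int\zeta U\,D^2G\,dx$.

\subsection{Modulation equations}
The second neutral parameter is the mean enthalpy $X(t):=\int\zeta HG\,dx$. Test~\eqref{eq:U} with $\zeta D^2G$ and~\eqref{eq:stefan} with $\zeta G$. Since $\int D^2G=0$, and terms containing $1-\zeta$ or derivatives of $\zeta$ are exponentially small, we obtain
\begin{align}
\dot\A&=\int\zeta D^2G\,d(\chi-\nu)+O(e^{-c/|t|}),\label{eq:modA}\\
\dot X&=-\frac1{|t|}\int\Big(\frac n2-\frac{|x|^2}{4|t|}\Big)\,g\,G\,dx+O(e^{-c/|t|}).\label{eq:modX}
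\end{align}
The main term in~\eqref{eq:modX} has a sign, and it controls the one in~\eqref{eq:modA}. Put $\delta(s):=\omega(|s|^{1/4})+|s|^{1/2}$.

\begin{lemma}[Drift of the shape]\label{lm:drift}
Let $\theta$ be confined up to $t_*$, and let $L\ge2K$. Then
\[
|\A(t)-\A(s)|\le C\big(\delta(s)+L^{-n}\big)\qquad\text{for }-1\le s<t\le-L^2r_*^2 .
\]
\end{lemma}
\begin{proof}
Let $t'\in[s,t]$. If $t'\le t_*$, then $I(t')\subset\bar B_{Kr(t')}$. Otherwise $I(t')\subset\bar B_{2Kr_*}$ by Lemma~\ref{lm:apriori}(1). In view of~\eqref{eq:r2}, in both cases
\[
I(t')\subset\bar B_{\sqrt{|t'|}},\qquad\int_{B_1}\chi G\,dx\le C\big(\delta(s)+L^{-n}\big).
\]
Splitting the integral at $|x|=|s|^{1/4}$ gives $\int\zeta|\theta|G\,dx\le C\delta(s)$. Thus $|X(t')|\le C(\delta(s)+L^{-n})$.

On the ice we have $\frac n2-\frac{|x|^2}{4|t'|}\ge\frac34$ and $|D^2G|\le CG/|t'|$. Also $g\ge\chi/2$ if $\epsilon$ is small. Integrating~\eqref{eq:modX} therefore gives
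\[
\int_s^t\int\zeta\chi|D^2G|\,dx\,dt'\le C\big(\delta(s)+L^{-n}\big).
\]
Finally $\nu(t')\le\nu(0)$ and $\sqrt{|t'|}\ge r_*$. So Lemma~\ref{lm:apriori}(2) and a dyadic decomposition give $\int\zeta|D^2G|\,d\nu(t')\le C|t'|^{N/2-1}$. Now integrate~\eqref{eq:modA}.
\end{proof}

Suppose that $\theta$ is confined. Then $\theta(0,0)=0$ by Lemmas~\ref{lm:nondeg}(2) and~\ref{lm:apriori}(1), so $\delta(s)\to0$ as $s\to0$. Letting $t_*\to0$ and then $L\to\infty$ in Lemma~\ref{lm:drift}, we find that
\begin{equation}\label{eq:A}
A:=\lim_{t\to0}\A(t)\quad\text{exists, and}\quad|A-\A(s)|\le C\delta(s).
\end{equation}

\subsection{The asymptotic shape}
The next proposition will be used twice. With $\theta_j=\theta$ it identifies the shape of the ice. With $\theta_j\ne\theta$ it closes the continuity argument.

\begin{prop}\label{pr:shape}
Let $\theta$ be confined, with $A$ as in~\eqref{eq:A}. Let $\theta_j$ be normalized solutions with uniform data, such that $\theta_j\to\theta$ and $U_j\to U$ uniformly on $\bar B_1\times[-1,1]$. Assume that $\theta_j$ is confined up to $t_j<0$, where $t_j\to0$, and let $\rho_j:=r_j(t_j)$.

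Then $A$ is positive definite and $\operatorname{tr}A=1$. If $\hat E$ is the dilate of $E_A$ with inradius $1$, then for each $\eta\in(0,1)$ and all large $j$
\[
(1-\eta)\rho_j\hat E\subset\{\theta_j(\cdot,t_j)<0\}\subset I_j(t_j)\subset(1+\eta)\rho_j\hat E .
\]
\end{prop}
\begin{proof}
We have $\rho_j\to0$ by~\eqref{eq:r2}, and $\theta_j\to0$ uniformly on any sets that shrink to $(0,0)$. Put
\[
P_j(x):=\rho_j^{-2}U_j(\rho_jx,0),\qquad W_j(x):=\rho_j^{-2}U_j(\rho_jx,t_j).
\]
By Lemma~\ref{lm:apriori}(2), $0\le W_j\le P_j\le C(1+|x|^2)$ for $|x|\le1/(2\rho_j)$. By the same lemma both sequences are locally uniformly precompact, and the rescaled measures $\nu_j$ have mass $O(\rho_j^N)$ on compact sets. It suffices to argue along a subsequence on which $P_j\to P$, $W_j\to W$ and $\chi_j(\rho_j\cdot,t_j)\rightharpoonup h$.

\emph{Step 1: $P=p_A$.} By~\eqref{eq:U}, $\Delta P=1$. Since $P\ge0$, $P(0)=0$ and $P$ grows at most quadratically, $P=p_{A'}$ with $\operatorname{tr}A'=1$. For fixed $L$, the functions $\rho_j^{-2}U_j(\rho_j\cdot,-L^2\rho_j^2)$ are bounded by $P_j$ and converge to $P$, because $\theta_j\to0$. By dominated convergence $\A_j(-L^2\rho_j^2)\to A'$. For fixed $s<0$ we have $\A_j(s)\to\A(s)$ and $\delta_j(s)\to\delta(s)$. Lemma~\ref{lm:drift} gives
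\[
|A'-\A(s)|\le C\big(\delta(s)+L^{-n}\big).
\]
Letting $L\to\infty$ and $s\to0$, we get $A'=A$.

\emph{Step 2: $h=\one_{\hat E}$.} The function $h$ takes values in $[0,1]$, equals $1$ on $B_1$ and vanishes outside $\bar B_K$. By Lemma~\ref{lm:nondeg}(1), $h=0$ a.e.\ on $\{W>0\}$.

The function $V:=p_A-W$ satisfies $V\ge0$, $V(0)=0$ and $\Delta V=h$. So $V+\Phi*h$ is harmonic and bounded below by $-C\log(2+|x|)$. It is therefore constant, and $V=V_h$. As $|x|\to\infty$, $V_h$ tends to a positive limit if $n\ge3$ and to $+\infty$ if $n=2$. Since $V_h\le p_A$, the matrix $A$ is positive definite.

Let $E'$ be the dilate of $E_A$ with $|E'|=\int h$. Then $h-\one_{E'}$ has integral zero, so we may integrate by parts. Using~\eqref{eq:ell} and $V=p_A$ on $\{h>0\}$,
\[
-\int|\nabla(V-V_{E'})|^2=\int(V-V_{E'})(h-\one_{E'})=\int(p_A-V_{E'})\,h+\int_{E'}W\ \ge\ 0 .
\]
Thus $h=\one_{E'}$ and $W=p_A-V_{E'}$. In particular $B_1\subset E'\subset B_K$.

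By the definition of $\rho_j$, the closure of $\{W_j>0\}$ meets $\partial B_1$. By the growth bound in Lemma~\ref{lm:nondeg}(1), so does the closure of $\{W>0\}$. Hence $E'=\hat E$. The same growth bound shows that $W_j$ vanishes near $(1-\eta)\overline{\hat E}$ for large $j$. Lemma~\ref{lm:nondeg}(2) now gives the first inclusion.

\emph{Step 3: no refrozen ice is left outside.} We use the variables $(x,t)\mapsto(\rho_jx,t_j+\rho_j^2t)$ and drop the index $j$. Constants may depend on $\eta$. Let $\Om:=B_{8K}\setminus(1+\eta/3)\overline{\hat E}$ and $\mathcal C:=\Om\times(-1,0]$.

Since $W>0$ on $\bar\Om$ and $\theta\to0$, we have $U>0$ in $\mathcal C$ for large $j$. So $\chi\le\nu$ there. By~\eqref{eq:r} and Lemma~\ref{lm:apriori}, in $\mathcal C$,
\[
\|g\|_{L^2(\mathcal C)}^2\le C\rho^N,\qquad\theta\ge-C\rho^N,\qquad\theta\ge c\rho^{N_0}\ \text{ for }|x|\ge5K .
\]
Let $z$ solve $z_t-\Delta z=g$ in $\mathcal C$ with zero initial and boundary values. Then $\|z_t\|_{L^2}\le\|g\|_{L^2}\le C\rho^{N/2}$. By~\eqref{eq:stefan}, $\tilde\theta:=\theta-z_t$ is caloric in $\mathcal C$.

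Apply the local maximum estimate to the subsolutions $\tilde\theta_-$ and $(c\rho^{N_0}-\tilde\theta)_+$. Away from the parabolic boundary of $\mathcal C$ it gives $\tilde\theta\ge-C\rho^{N/2}$, and $\tilde\theta\ge c\rho^{N_0}-C\rho^{N/2}$ on $\{|x|=6K\}$. Since $N/2>N_0$, Harnack's inequality yields $\tilde\theta\ge2\sigma$, with $\sigma=c'\rho^{N_0}$, on
\[
\mathcal C':=\big(B_{3K}\setminus(1+2\eta/3)\hat E\big)\times[-1/4,0].
\]
Consequently
\[
|\{\theta<\sigma\}\cap\mathcal C'|\le\sigma^{-2}\|z_t\|^2_{L^2}\le C\rho^{(n+2)N_0}=o\big(\sigma^{(n+2)/2}\big).
\]
Lemma~\ref{lm:dg}, applied in cylinders of a fixed small radius, gives $\theta(\cdot,0)\ge\sigma/2$ on $\bar B_{2K}\setminus(1+\eta)\hat E$. There is no ice outside $\bar B_K$, by~\eqref{eq:conf}.
\end{proof}

\section{The energy and the melting rate}\label{se:energy}
Let $\theta$ be confined and let $E:=E_A$. By Proposition~\ref{pr:shape} with $\theta_j=\theta$, the sets $\{\theta(\cdot,t)<0\}$ and $I(t)$ lie between $(1\pm o(1))\lambda(t)E$, where $\lambda$ is a constant multiple of $r$. It remains to show that $\lambda(t)\sim\lambda_n(|t|)$.

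We pass to the variables $y=x/\sqrt{|t|}$, $\tau=-\log|t|$, and put $\mu:=\lambda/\sqrt{|t|}$. By~\eqref{eq:r2}, $\mu\to0$. A prime denotes $d/d\tau$, and
\[
\av f:=(4\pi)^{-n/2}\int f e^{-|y|^2/4}dy,\qquad\|f\|^2:=\av{f^2},\qquad\Lop:=\Delta-\tfrac y2\cdot\nabla .
\]
Recall the spectral gap $\|f-\av f\|^2\le2\|\nabla f\|^2$. All cut-off errors are $O(e^{-\tau})$. So is $\theta_-$, by Lemma~\ref{lm:apriori}(1) and~\eqref{eq:r2}.

\subsection{The energy estimate}
Let $\phi:=\zeta\theta_+$ and $\Theta:=\av\phi$. Note that $\Theta\to0$.
\begin{lemma}\label{lm:energy}
As $\tau\to\infty$ we have $\|\phi-\Theta\|=o(\Theta)$, and $e^{\alpha\tau}\Theta\to\infty$ for every $\alpha>0$. The ratio $\Theta(\tau+s)/\Theta(\tau)$ tends to $1$ locally uniformly in $s$, and for large $\tau$ it is at most $2$ for all $s\ge0$.
\end{lemma}
\begin{proof}
Since $\theta_+$ is a subsolution,
\begin{equation}\label{eq:en}
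(\|\phi\|^2)'\le-2\|\nabla\phi\|^2+O(e^{-\tau})\le-\|\phi-\Theta\|^2+O(e^{-\tau}).
\end{equation}
Let $\psi\ge0$ be the first Dirichlet eigenfunction of $-\Lop$ in $\{1/L<|y|<L\}$, extended by zero, with $\|\psi\|=1$ and eigenvalue $\alpha$. (A similar barrier appears in~\cite{FRS}.) Points have zero capacity for $n\ge2$, so $\alpha\to0$ as $L\to\infty$. Assume $\alpha<1/16$. The spectral gap gives
\[
1-\av\psi^2=\|\psi-\av\psi\|^2\le2\alpha .
\]
We impose an orthogonality condition by writing
\[
\phi=\beta(\tau)\psi+\varphi,\qquad\av{\varphi\psi}=0 .
\]
For large $\tau$, $\phi$ is a positive solution of $\phi_\tau=\Lop\phi$ near the support of $\psi$. Since $\Lop\psi\ge-\alpha\psi$ in the sense of distributions, we get $\beta>0$ and $\beta'\ge-\alpha\beta$.

Next, $\|\varphi\|\le\|\phi-\Theta\|+\sqrt{2\alpha}\,\Theta$, so $\|\varphi\|^2\le2\|\phi-\Theta\|^2+4\alpha\|\phi\|^2$. The quotient $q:=\|\phi\|^2/\beta^2=1+\|\varphi\|^2/\beta^2$ therefore satisfies, by~\eqref{eq:en},
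\[
q'\le-\tfrac12(q-1)+4\alpha q+o(1).
\]
Hence $\limsup q\le(1-8\alpha)^{-1}$. Since $\|\phi-\Theta\|\le\|\varphi\|+\sqrt{2\alpha}\,\beta$ and $\alpha$ is arbitrarily small,\[
\|\phi-\Theta\|=o(\|\phi\|),\qquad\Theta\sim\|\phi\| .
\]
The remaining claims follow because $e^{\alpha\tau}\beta$ is nondecreasing, while $\|\phi\|^2$ is nonincreasing up to an error $O(e^{-\tau})$.
\end{proof}

The local maximum estimate for subsolutions now gives $\phi\le C\Theta$ for $|y|\le1$. So for any weight $\Gamma$ that is integrable in $B_1$ and bounded by a polynomial outside $B_1$,
\begin{equation}\label{eq:weights}
\av{\zeta\theta\,\Gamma}=\big(\av\Gamma+o(1)\big)\Theta .
\end{equation}

\subsection{A singular momentum}
In the new variables~\eqref{eq:stefan} reads $H_\tau=\Lop\theta+\frac y2\cdot\nabla g$. We test it with
\[
\Gamma:=(4\pi)^{n/2}\Phi\quad(n\ge3),\qquad\Gamma:=-\log(|y|^2/4)\quad(n=2).
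\]
This is allowed because the origin lies in $\{\theta<0\}$, where $\theta$ is smooth and $\chi=1$. We have $\Lop\Gamma=-(4\pi)^{n/2}\delta_0+\Lambda$, where $\Lambda=\frac{n-2}2\Gamma$ if $n\ge3$ and $\Lambda=1$ if $n=2$. In both cases $\av\Lambda=1$. Put
\[
Y:=-\av{\zeta H\Gamma},\qquad F:=\av g,\qquad J:=\av{g\Gamma}.
\]
Since $\theta|_{y=0}=O(e^{-\tau})$, the test gives
\begin{equation}\label{eq:modY}
Y'=-\av{\zeta\theta\Lambda}+\big\langle g\big(\tfrac n2\Gamma-\Lambda-\tfrac{|y|^2}4\Gamma\big)\big\rangle+O(e^{-\tau}).
\end{equation}
Here $\frac n2\Gamma-\Lambda$ equals $\Gamma$ if $n\ge3$ and $\Gamma-1$ if $n=2$. Equation~\eqref{eq:modX} becomes
\begin{equation}\label{eq:modX2}
X'=-\tfrac n2F\,\big(1+O(\mu^2)\big)+O(e^{-\tau}),\qquad F\sim(4\pi)^{-n/2}|E|\mu^n .
\end{equation}

The ice shrinks to $y=0$, so $F=o(J)$ and $J\to0$. By~\eqref{eq:weights} and~\eqref{eq:modY},
\[
Y=J-\big(\av\Gamma+o(1)\big)\Theta,\qquad Y'=(1+o(1))J-(1+o(1))\Theta .
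\]
Hence $Y\to0$ and $Y'=(1+o(1))Y+(\av\Gamma-1+o(1))\Theta$. Integrating from $\tau=\infty$ and using Lemma~\ref{lm:energy}, we obtain
\begin{equation}\label{eq:match}
Y=\big(1-\av\Gamma+o(1)\big)\Theta,\qquad J\sim\Theta\sim X .
\end{equation}
The last relation holds because $X=\av{\zeta\theta}-F$. In particular $e^{-\tau}=o(F\mu^2)$.

\subsection*{Proof of Theorem~\ref{th:main}(1)}
By Lemma~\ref{lm:normalize} we may assume that $\theta$ is confined. The rescaling used there only shifts $\tau$ by a constant, and this does not affect the claim.

\emph{The case $n\ge3$.} Dirichlet's formula for the potential of an ellipsoid gives
\[
k:=(\Phi*\one_E)(0)=\frac{d_1\cdots d_n}4\int_0^\infty\prod_i(d_i^2+s)^{-1/2}ds=\frac{n|E|}{2(n-2)|\mathbb S^{n-1}|}.
\]
Since $J\sim k\mu^2$, the function $\hat\mu:=(X/k)^{1/2}$ satisfies $\hat\mu\sim\mu$. By~\eqref{eq:modX2}, $(\hat\mu^{2-n})'\to1/c_n$. Thus $\mu\sim(c_n/\tau)^{1/(n-2)}$.

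\emph{The case $n=2$.} Here one more order is needed. We have $\av\Gamma=\gamma$, and the mean of $\log|y|$ over $E$ is $\log\frac{d_1+d_2}2-\frac12=-\frac12$. Therefore
\[
F\sim k\mu^2/4,\qquad J=F\big(\log(4/\mu^2)+1+o(1)\big),\qquad k:=|E|/\pi .
\]
Define $\ell\to\infty$ by $X=k\ell e^{-\ell}$. By~\eqref{eq:match} and~\eqref{eq:modX2},
\[
\ell=\log(4/\mu^2)+o(1),\qquad F\sim X/\ell,\qquad\ell'\sim1/\ell .
\]
Since $\av{\zeta\theta}=X+F$, equation~\eqref{eq:modY} now reads
\[
Y'=-X-2F+J+o(F)=-X+(\ell-1)F+o(F).
\]
We eliminate $F$ by means of the corrected momentum $Z:=\ell X+Y$. Using $\ell X'=-\ell F+o(F)$, $\ell'X=F+o(F)$ and~\eqref{eq:match}, we get
\[
Z'=-X+o(X/\ell),\qquad Z=\big(\ell+1-\gamma+o(1)\big)X .
\]
So $-(\log Z)'=(\ell+1-\gamma+o(1))^{-1}$. Define $\hat\ell\to\infty$ by $Z=k\hat\ell^2e^{-\hat\ell}$. Then $\hat\ell=\ell+o(1)$, and $-(\log Z)'=(1-2/\hat\ell)\hat\ell'$. Hence
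\[
\big(\hat\ell-1-\gamma+o(1)\big)\,\hat\ell'=1 .
\]
Integration gives $\frac12(\hat\ell-1-\gamma)^2+o(\hat\ell)=\tau$, so $\ell=\sqrt{2\tau}+1+\gamma+o(1)$. Thus
\[
\mu\sim2e^{-\ell/2}\sim2e^{-(1+\gamma)/2}e^{-\sqrt{\tau/2}},
\]
which is the claim.\qed

\section{Asymptotic stability}\label{se:stab}
\subsection*{Proof of Theorem~\ref{th:main}(2)}
Normalize $\theta$ as in Lemma~\ref{lm:normalize}, in such a way that $\theta_j\to\theta$ uniformly near $\bar B_1\times[t_0,1]$. Then $I(t)\subset\bar B_{Kr(t)/2}$ for $-1\le t<0$. Proposition~\ref{pr:shape} with the constant sequence shows that
\begin{equation}\label{eq:room}
\hat E\subset B_{K/2}.
\end{equation}

\emph{Step 1: centering.} For large $j$ we have $\theta_j(t_0)<0$ near $\bar B_1$, and $U_j\to U$ uniformly. The function $U$ is positive for $t>0$, and at $t=0$ it vanishes only at the origin. For fixed $t<0$, $U_j(t)$ vanishes near the origin for large $j$, by Lemma~\ref{lm:nondeg}(1). So there is a last time $T_j$ at which $U_j$ has a zero $\ba_j\in\bar B_{1/2}$, and $(\ba_j,T_j)\to(0,0)$.

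Translate $\theta_j$ so that this point becomes the origin. We still have $\theta_j\to\theta$ and $U_j\to U$, and $\theta_j$ is normalized for large $j$.

Fix $t_*<0$. For large $j$, Lemma~\ref{lm:nondeg}(1) gives $r_j\ge\frac34r$ on $[-1,t_*]$. Also $\theta_j>0$ on the compact set $\{\frac34Kr(t)\le|x|\le1,\ -1\le t\le t_*\}$. Hence the data are uniform, and $\theta_j$ is confined up to $t_*$ for large $j$. It follows that
\[
t_j:=\sup\{t_*<0:\ \theta_j\text{ is confined up to }t_*\}\ \to\ 0 .
\]

\emph{Step 2: $t_j=0$ for large $j$.} Assume that $t_j<0$ along a subsequence. Near any point with $|x|>Kr_j(t_j)$, the function $\theta_j$ is positive and caloric just before time $t_j$. So it is positive at time $t_j$, and $\theta_j$ is confined up to $t_j$. By Lemma~\ref{lm:apriori}, $r_j(t_j)>0$.

Proposition~\ref{pr:shape} and~\eqref{eq:room} give the improved bound
\[
I_j(t_j)\subset B_{3Kr_j(t_j)/4}
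\]
for large $j$. Since $\theta_j$ and $r_j$ are continuous, \eqref{eq:conf} then holds slightly beyond $t_j$. This contradicts the definition of $t_j$.

\emph{Step 3: conclusion.} For large $j$, $\theta_j$ is confined. By Lemma~\ref{lm:nondeg}(2), $\theta_j(t)<0$ on $B_{r_j(t)}$ for $-1\le t<0$. Lemma~\ref{lm:apriori}(1) with $s\to0$ gives $I_j(t)\subset\{0\}$ for $0\le t\le1$. So $\theta_j$ is caloric for $t>0$, and hence positive. Thus the origin is a non-flat melting point of $\theta_j$, and the last ice in $B_1$ disappears there.

By~\eqref{eq:A}, $|A_j-\A_j(s)|\le C\delta_j(s)$ with $C$ independent of $j$. Letting $j\to\infty$ and then $s\to0$ gives $A_j\to A$. The ellipsoids $E_j=E_{A_j}$ have bounded eccentricity, and each of their limits satisfies~\eqref{eq:ell} with the matrix $A$. Therefore $E_j\to E$.\qed

\subsection*{Proof of Corollary~\ref{co:radial}}
The melting point of the radial solution is non-flat, and its ellipsoid is the unit ball. Let the data $H_j(0)$ be bounded by $M$, with $\|H_j(0)-H(0)\|_{L^1}\to0$. By the $L^1$-contraction property and the uniform modulus of continuity, $\theta_j\to\theta$ locally uniformly for $t>0$. Now apply Theorem~\ref{th:main}.\qed

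\appendix
\section{Proof of Lemma~\ref{lm:dg}}
By scaling we may take $\varrho=1$. Regard $\theta$ as a nondecreasing Lipschitz function of $H$. For $\sigma/2\le k\le\sigma$ put $\mathcal B(H):=\int_H^k(k-\theta(s))_+\,ds$. Since $\theta\ge-\sigma$,
\[
c\,(k-\theta)_+^2\le\mathcal B(H)\le C\sigma\one_{\{\theta<k\}} .
\]
Test~\eqref{eq:stefan} with $(k-\theta)_+\xi^2$, where $\xi$ is a cut-off function vanishing on the parabolic boundary of $Q_1$. For $f:=(k-\theta)_+\xi$ this gives
\[
\sup_t\int f^2+\iint|\nabla f|^2\le C\sigma\,\big\||\nabla\xi|^2+|\xi_t|\big\|_\infty\,\big|\{\theta<k\}\cap\operatorname{supp}\xi\big| .
\]
By the parabolic Sobolev inequality, $\iint f^2$ is at most $C|\{f>0\}|^{2/(n+2)}$ times the left-hand side.

Take $k_i=\sigma(1+2^{-i})/2$ and $\varrho_i=(1+2^{-i})/2$, with $\xi$ a cut-off between $Q_{\varrho_{i+1}}$ and $Q_{\varrho_i}$. The numbers $y_i:=|\{\theta<k_i\}\cap Q_{\varrho_i}|$ then satisfy
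\[
y_{i+1}\le C\,16^i\,\sigma^{-1}y_i^{1+2/(n+2)} .
\]
Hence $y_i\to0$ if $y_0\le c\,\sigma^{(n+2)/2}$. The lemma follows by continuity of $\theta$.\qed

\end{document}
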